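\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\zero}{\mathbf 0}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{T_{\mathrm{mix}}}

\begin{document}
\title[Polynomial mixing at the first-order Potts transition]{Polynomial mixing at the first-order transition of the Potts model in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

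\begin{abstract}
We consider the critical random-cluster and Potts models on $\Z^d$ for $d\ge3$ and $q$ large, where the ordered and disordered phases coexist. On a torus of side $n$, the Glauber and Swendsen--Wang dynamics are known to need time $\exp(cn^{d-1})$ to mix. Free or wired boundary conditions should remove this bottleneck, but bounds to that effect were available only in the plane.

We show that on a box with free or wired boundary conditions, the random-cluster and Swendsen--Wang dynamics mix in time $n^{O(1)}$ in every dimension $d\ge3$. So does the single-site Potts dynamics with free boundary conditions. As in the work of Martinelli--Toninelli and Lubetzky--Martinelli--Sly--Toninelli on the planar Ising model, we use censoring and drive the phase boundary by small changes of the boundary conditions. Since flat interfaces are rigid when $d\ge3$, these changes are made to act on a defect line inside the interface. The main estimate is that this line can be translated by one lattice unit in polynomial time.
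\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The $q$-state Potts model on $\Z^d$ with $q$ large is the basic example of a first-order transition driven by temperature. At its critical point, $q$ ordered phases coexist with a disordered one~\cite{KS,LMMRS}. In the random-cluster (FK) representation these become two phases, the wired and the free.

Coexistence has a severe effect on dynamics. Borgs et al.~\cite{BCF} proved that on a torus of side $n$ it slows down not only the Glauber dynamics but also the Swendsen--Wang algorithm, which was designed to jump between phases. Borgs, Chayes and Tetali~\cite{BCT} later found the order of the mixing time to be $\exp(\Theta(n^{d-1}))$.

The picture should change completely in a box whose boundary conditions (b.c.) select one phase. A droplet of the other phase can then lower its surface energy by shrinking, and one expects polynomial mixing. In the plane, Gheissari and Lubetzky~\cite{GL1} proved a bound of $\exp(n^{o(1)})$ for the FK and Swendsen--Wang dynamics at large $q$, and the polynomial prediction is stated in~\cite{GL2}. For $d\ge3$ we know of no improvement on the bound $\exp(O(n^{d-1}))$, which ignores the b.c.\ altogether.

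In this work we prove polynomial mixing for all $d\ge3$ and large $q$. Our starting point is the idea behind the bounds of Martinelli and Toninelli~\cite{MT} and of Lubetzky, Martinelli, Sly and Toninelli~\cite{LMST} for the planar Ising model with plus b.c. Altering the b.c.\ on a tiny set is cheap, yet it pulls on an open contour and thereby displaces the phase boundary. Censoring turns equilibrium estimates on that contour into a bound from the worst initial state.

When $d\ge3$ the phase boundary is a rigid hypersurface, which does not respond to such a pull. We therefore use b.c.\ that force a unit step in the interface, a unit step in that step, and so on, until a one-dimensional defect is left. This line takes the place of the open contour. By moving its two endpoints we sweep it across the box again and again, each time removing one two-dimensional layer of the unwanted phase.

Two ingredients make this work. The first is an equilibrium description of the system with its defect line, obtained by lowering the dimension one unit at a time. The second is a flow that translates the line by one unit. We take two samples that are independent given the approximate position of the line, and exchange them from left to right. Translation invariance and a counting argument bound the congestion directly. There is thus no recursion over scales, which is what made the bound of~\cite{LMST} quasi-polynomial.

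\subsection{Dynamics for the FK and Potts models}
A configuration $\omega$ declares each edge of $\Z^d$ open or closed. We write $\zero$ and $\one$ for the all-closed and all-open configurations. For a finite $\Lambda\subset\Z^d$, let $E_\Lambda$ be the set of edges with both endpoints in $\Lambda$. The FK measure $\phi_\Lambda^\zeta$ with b.c.\ $\zeta$ lives on the configurations equal to $\zeta$ off $E_\Lambda$, and is proportional to
\[
 w(\omega)=v^{\#\{\text{open edges in }E_\Lambda\}}\,q^{\#\{\text{finite clusters meeting }\Lambda\}},\qquad v=\frac p{1-p}.
\]
The \emph{free} and \emph{wired} measures are $\phi^\zero_\Lambda$ and $\phi^\one_\Lambda$. Throughout, $p=p_c(q,d)$ is the critical value and $\Lambda_n=[-n,n]^d\cap\Z^d$. See~\cite{Gr} for background.

In the \emph{FK dynamics}, each edge of $E_\Lambda$ is resampled at rate one from its conditional law given the other edges. For integer $q$, the critical Potts measure on $\Lambda$ with free b.c.\ gives $\sigma\in\{1,\dots,q\}^\Lambda$ a probability proportional to $(1+v)^{\#\{xy\in E_\Lambda:\ \sigma_x=\sigma_y\}}$. Its \emph{Glauber dynamics} resamples each spin at rate one.

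The two models are the marginals of the Edwards--Sokal measure~\cite{ES}, which gives weight $v^{\#\{\text{open edges}\}}$ to each pair $(\sigma,\omega)$ with $\sigma$ constant on the clusters of $\omega$. The \emph{Swendsen--Wang dynamics}~\cite{SW} alternately resamples $\omega$ given $\sigma$ and $\sigma$ given $\omega$. For each of these chains, $\tmix$ is the first time at which the total-variation distance $\|\cdot\|$ from equilibrium is at most $1/4$ for all initial states.

\subsection{Main results}

\begin{maintheorem}\label{thm:FK}
For every $d\ge3$ there is $q_0(d)$ such that the following holds for all real $q\ge q_0$. There is $C=C(d,q)$ such that the critical FK dynamics on $\Lambda_n$, with free or with wired boundary conditions, satisfies
\[
 \tmix\le n^C\qquad\text{for all }n\ge2.
\]
\end{maintheorem}

On any graph, the spectral gap of the Swendsen--Wang dynamics is at least a constant times that of the discrete-time FK dynamics~\cite{Ul}. Monochromatic b.c.\ are covered by identifying the boundary to one vertex; see~\cite[\S2]{GL2}. Since $\tmix$ and the inverse gap agree up to a factor polynomial in $n$, we obtain the next statement.

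\begin{maincoro}
For $d\ge3$ and integer $q\ge q_0(d)$, the Swendsen--Wang dynamics for the critical Potts model on $\Lambda_n$, with free or with monochromatic boundary conditions, has $\tmix\le n^{C(d,q)}$.
\end{maincoro}

No such general comparison holds for the Potts Glauber dynamics, which moreover is not monotone. Nevertheless, the process that we build to dominate the FK dynamics can be used to control it.

\begin{maintheorem}\label{thm:Potts}
For $d\ge3$ and integer $q\ge q_0(d)$, the Glauber dynamics for the critical Potts model on $\Lambda_n$ with free boundary conditions has $\tmix\le n^{C(d,q)}$.
\end{maintheorem}

Our exponents are far from the value $2$ suggested by motion by curvature. The assumption that $q$ is large is needed for the equilibrium estimates, which rest on cluster expansions.

\subsection{Related work}
For the planar Ising model with plus b.c., the bounds $\exp(n^{o(1)})$ of~\cite{MT} and $n^{O(\log n)}$ of~\cite{LMST} were very recently improved to $n^{O(1)}$ by Ganguly and Gheissari~\cite{GG}. They use the censoring inequality of Peres and Winkler~\cite{PW} to reduce the problem to a sequence of warm starts, and our Section~\ref{sec:scheme} is a reduction of the same kind. Their warm-start estimate comes from a multiscale analysis based on Ornstein--Zernike theory, neither of which is used here. For the Ising model with $d\ge3$, Sugimine~\cite{Su} obtained the bound $\exp(n^{d-2+o(1)})$.

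At the first-order Potts transition one can avoid worst-case initial states. Gheissari and Sinclair~\cite{GS} start the FK dynamics on the torus from a suitable mixture of $\zero$ and $\one$, and~\cite{BCHPT} gives a sampler based on the cluster expansion.

Our equilibrium analysis iterates Dobrushin's decomposition of an interface into walls~\cite{Do}, with decorations as in~\cite{HKZ} and a device from~\cite{DKS} that makes their weights positive. Rigidity of the flat order--disorder interface was proved in~\cite{MMRS}, and steps on Ising interfaces were studied in~\cite{BEF}. The flow combines the encoding of canonical paths by complementary configurations~\cite{JS} with the exchange of disagreement clusters~\cite{vdB}. Flows between coupled pairs of measures are developed in~\cite{CFJ}, and their use along a path of measures in~\cite{HJL}.

\section{Preliminaries}\label{sec:prelim}

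Except in Section~\ref{sec:eq} and \S\ref{sec:sparse}, constants $C,M$ may depend on $d$ and $q$. They may change from line to line, and $n$ is assumed large.

\subsection{Connectivity}
``Connected'' refers to nearest-neighbor adjacency, and ``$*$-connected'' to adjacency in the $\ell^\infty$ norm. We write $\bar S$ for the set of sites within $\ell^\infty$-distance $1$ of $S$. The next facts are standard consequences of the simple connectivity of $\mathbb R^m$; see~\cite{Ti}.

\begin{Lemma}\label{lem:top}
Let $m\ge2$.
\begin{enumerate}[(i)]
\item If $S\subset\Z^m$ is $*$-connected and $O$ is a component of $\Z^m\setminus S$, then $\bar S\cap O$ is connected.
\item If $K\subset\Z^m$ is finite and connected, then the set $\partial K$ of its sites that have a neighbor in the infinite component of $\Z^m\setminus K$ is $*$-connected.
\end{enumerate}
\end{Lemma}

A set of vertices is \emph{$L$-small} if it lies in a finite connected set $F\subset\Z^d$ that has a connected complement and at most $L$ boundary edges. A \emph{slice} is a hyperplane $\{x_1=j\}$. A cluster is \emph{nontrivial} if it contains an edge.

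\subsection{The grand coupling}
Attach a uniform variable to each ring of the clock of each edge $e$. The edge becomes open if this variable is at most $p$ and its endpoints are joined by an open path avoiding $e$, or if it is at most $v/(v+q)$. Otherwise it becomes closed. All our configurations have at most one infinite cluster, so this rule realizes the FK dynamics in every domain. It preserves the order between configurations of $\Z^d$.

\subsection{Warm starts}
Let $P_t$ be a finite reversible semigroup with stationary law $\pi$ and Dirichlet form $\cE$.

\begin{Lemma}\label{lem:warm}
Suppose that $\nu\le M\pi$ and that $|\nu(f)-\pi(f)|\le K\sqrt{\cE(f,f)}+\delta\|f\|_\infty$ for all $f$. Then $\|\nu P_t-\pi\|^2\le K\sqrt{M/t}+\delta M$.
\end{Lemma}
\begin{proof}
Let $g=d\nu/d\pi$ and $f=P_{2t}g$. Then $\|\nu P_t-\pi\|^2\le\pi((P_tg-1)^2)=\nu(f)-\pi(f)$. Moreover $\|f\|_\infty\le M$, and the spectral theorem gives $\cE(f,f)\le\pi(g^2)\sup_{x\ge0}xe^{-4tx}\le M/t$.
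\end{proof}

\subsection{A two-color representation}\label{sec:color}
Following~\cite{CM}, color each nontrivial finite cluster blue with probability $1-1/q$, and color all other open edges red. The law $\hat\phi^\zeta_\Lambda$ of the colored configuration is proportional to
\[
 \hat w=v^{\#\{\text{open edges in }E_\Lambda\}}\,q^{\#\{\text{isolated vertices in }\Lambda\}}\,(q-1)^{\#\{\text{blue components}\}}.
\]
It lives on the colorings in which open edges off $E_\Lambda$ are red and no vertex is a \emph{conflict}, meaning that it meets both colors. (For all our b.c., the open edges off $E_\Lambda$ are joined to infinity outside $E_\Lambda$.)

Given two colored configurations, call an edge \emph{bad} unless it is closed in both or red in both. Exchanging the two configurations on any set of edges does not change the set of bad edges. Exchanging them on a whole connected component of bad edges creates no conflict and preserves the product of the weights. Indeed, the edges at any one vertex, and likewise any blue component, are then transferred together or not at all.

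\section{A censoring scheme with moving boundary conditions}\label{sec:scheme}

In this section we prove Theorem~\ref{thm:FK} assuming two estimates, whose proofs occupy Sections~\ref{sec:eq} and~\ref{sec:proofs}. Set
\[
 H_i=n^{2^i},\qquad R=\prod_{i=1}^d[-H_i,H_i]\cap\Z^d .
\]
For $u=(u_2,\dots,u_d)$, let $\zeta_u$ be the configuration whose open edges are those with both endpoints in
\[
 \{x:\ (x_d,x_{d-1},\dots,x_2)\le(u_d,u_{d-1},\dots,u_2)\text{ in the lexicographic order}\}.
\]
For $d=3$ this is a horizontal interface with a unit step along the line $x_2=u_2$, $x_3=u_3$. We put $\mu_u=\phi_R^{\zeta_u}$, always with $|u_2|\le n^3$ and $|u_i|\le2n$ for $i\ge3$. List the vertices of $R$ by increasing $\ell^\infty$ norm, and let $\Lambda^{(j)}$ consist of the first $j$ of them. These sets have connected complements, and $\Lambda_n$ is one of them.

The \emph{schedule} is the following sequence of measures.
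\begin{enumerate}[(1)]
\item The measures $\phi^\one_{\Lambda^{(j)}}$, as $\Lambda^{(j)}$ grows from $\emptyset$ to $R$.
\item For each $(u_d,\dots,u_3)\in[-2n,2n]^{d-2}$, in decreasing lexicographic order, a \emph{run}: the measures $\mu_u$ with $u_2=n^3,n^3-1,\dots,-n^3$.
\item The measures $\phi^\zero_{\Lambda^{(j)}}$, as $\Lambda^{(j)}$ shrinks from $R$ to $\emptyset$.
\end{enumerate}
It has at most $n^C$ terms. Two consecutive terms are \emph{adjacent} if both belong to (1), both to (3), or both to the same run. Otherwise they form a \emph{junction}.

\subsection{Two key estimates}
From now on $L$ denotes an integer with $\log n\le L\le n^{1/3}$.

\begin{Proposition}\label{prop:junction}
At a junction, the marginals of the two measures on $E_{\Lambda_n}$ are within total-variation distance $n^Ce^{-L}$.
\end{Proposition}

\begin{Proposition}\label{prop:transport}
Let $\mu$ and $\pi=\phi_\Lambda^\zeta$ be adjacent, in either order. Let $\nu$ be the law of a sample of $\mu$ after it is overwritten by $\zeta$ off $E_\Lambda$. Then $\nu\le M\pi$, and for all $f$,
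\[
 |\nu(f)-\pi(f)|\le e^{CL}\sqrt{\cE(f,f)}+n^Ce^{-L}\|f\|_\infty ,
\]
where $\cE$ is the Dirichlet form of the FK dynamics for $\pi$.
\end{Proposition}

\subsection{Proof of Theorem~\ref{thm:FK}}\label{sec:pf1}
Consider first the free b.c. We define a process $Y_t$ that starts from $\one$ and follows the schedule up to the term $\phi^\zero_{\Lambda_n}$.

To pass from $\mu$ to an adjacent measure $\pi=\phi^\zeta_\Lambda$, overwrite $Y$ by $\zeta$ off $E_\Lambda$. Then run the grand coupling for a time $T$, censoring all updates off $E_\Lambda$. Finally, replace $Y$ by an exact sample of $\pi$, optimally coupled with it. At a junction, just replace $Y$ by a sample of the next measure, optimally coupled on $E_{\Lambda_n}$. We say that the scheme \emph{fails} if some replacement changes an edge of $E_{\Lambda_n}$.

By Lemma~\ref{lem:warm} and the two propositions, taking $T=e^{CL}$ makes the probability of failure at most $n^Ce^{-L/2}$. This is at most $n^{-d-1}$ when $L$ is a large multiple of $\log n$. The total time $t_*$ is then polynomial in $n$.

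Let $X_t^\one$ be the FK dynamics on $\Lambda_n$ with free b.c., started with $E_{\Lambda_n}$ open. It is closed off $E_{\Lambda_n}$. At all times, each edge of $E_{\Lambda_n}$ is either updated in $Y$ or held open in $Y$. So unless the scheme fails, $X^\one_t\le Y_t$ for all $t\le t_*$.

In the same way, following the schedule backwards from its last term to $\phi^\zero_{\Lambda_n}$ gives a process that lies below the dynamics $X^\zero_t$ started from $\zero$. Continue it in equilibrium until time $t_*$. Both comparison processes then have law $\phi^\zero_{\Lambda_n}$, so
\begin{equation}\label{eq:coalesce}
 \P(X^\one_{t_*}\ne X^\zero_{t_*})\le\sum_{e\in E_{\Lambda_n}}\big[\P(e\text{ is open in }X^\one_{t_*})-\P(e\text{ is open in }X^\zero_{t_*})\big]\le\frac{2|E_{\Lambda_n}|}{n^{d+1}}=o(1).
\end{equation}
Every other trajectory lies between these two, and hence $\tmix\le t_*$.

For the wired b.c., stop both processes at $\phi^\one_{\Lambda_n}$ instead. It is now the lower process that goes through the runs, in reverse. It stays below the dynamics, which is open off $E_{\Lambda_n}$, because each edge of $E_{\Lambda_n}$ is either updated in it or held closed. \qed

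\section{Equilibrium estimates for lexicographic boundary conditions}\label{sec:eq}

In this section $C$ depends only on $d$, and $\eps$ denotes a quantity that depends only on $d,q$ and tends to $0$ as $q\to\infty$. Both may change from line to line.

We will define a countable set of \emph{contours}. Each contour $\gamma$ has a \emph{size} $s(\gamma)\in\{1,2,\dots\}$ and a \emph{body}, which is a finite subset of $\Z^d$, with the following properties.
\begin{enumerate}
\item[(B1)] The body of $\gamma$ is covered by $3^{d-1}s(\gamma)$ lines parallel to $e_1$, and by $3s(\gamma)$ consecutive slices.
\item[(B2)] At most $C^s$ contours of size $s$ have a given vertex in their body.
\end{enumerate}
Given $u$ and a \emph{profile} $\theta:\Z\to\Z$, let $\zeta[\theta]$ be the configuration in which each edge $\{x,x+e_i\}$ has the state that it has in $\zeta_{(\theta(x_1),u_3,\dots,u_d)}$. Our aim is to show that a typical configuration consists of such a background together with a dilute family of contours.

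\begin{Theorem}\label{thm:structure}
Let $\omega$ be a sample of $\phi^{\zeta_u}_{R'}$, where $R'\in\{R,R\pm e_2\}$. It can be coupled with a family $\Gamma$ of contours and a profile $\theta$ so that, for all distinct $\gamma_1,\dots,\gamma_r$,
\begin{equation}\label{eq:peierls}
 \P(\gamma_1,\dots,\gamma_r\in\Gamma)\le Cn^2\prod_{i}\eps^{s(\gamma_i)},
\end{equation}
and so that the following hold with probability at least $1-n^Ce^{-L}$.
\begin{enumerate}[(a)]
\item Each edge on which $\omega$ differs from $\zeta[\theta]$, and each edge of a finite cluster of $\omega$, has both endpoints in the body of one member of $\Gamma$.
\item $\theta=u_2$ off $[-H_1,H_1]$, and $|\theta(a)-\theta(b)|\le3(|a-b|+L)$ for all $a,b$.
\item All finite clusters of $\omega$ are $L$-small.
\end{enumerate}
The same holds for $\phi^\zero_{\Lambda^{(j)}}$ and $\phi^\one_{\Lambda^{(j)}}$, with $\zeta[\theta]$ replaced by $\zero$ or $\one$ and without (b).
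\end{Theorem}

We translate so that $u=0$. We write $\zeta=\zeta_u$, and let $R_k$ be the projection of $R'$ on the first $d-k$ coordinates.

\subsection{Fibers and defects}
Let $0\le k\le d-1$. A \emph{site of level $k$} is a point $x\in\Z^{d-k}$. Its \emph{fiber} is the set $\{x\}\times\Z^k$ together with the states of all edges incident to it. If $k\ge1$, the \emph{column} of $x$ is the set $\{x\}\times\Z$ of sites of level $k-1$. An object lies \emph{over} $S\subset\Z^{d-k}$ if its projection is contained in $S$.

Let $\zeta^{0,0}=\zero$ and $\zeta^{0,1}=\one$. For $k\ge1$ and $g\in\Z$, let the open edges of $\zeta^{k,g}$ be those with both endpoints in
\[
 \{x:\ (x_d,\dots,x_{d-k+2},x_{d-k+1})\le(0,\dots,0,g)\text{ in the lexicographic order}\}.
\]
Thus $\zeta^{1,g}$ is a flat interface at height $g$, $\zeta^{2,g}$ has a straight step at position $g$, and $\zeta=\zeta^{d-1,0}$. At level $k$ we only consider configurations $\omega$ that differ in finitely many edges from one of the following: some $\zeta^{l,g}$ with $l\ge k$, or a configuration equal to $\zeta^{d-1,g}$ to the left of a slice and to $\zeta^{d-1,g'}$ to its right.

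A \emph{face} at a non-isolated vertex is a direction $\pm e_i$ in which the edge at that vertex is closed. For $1\le j\le k$, each fiber of level $j$ has an \emph{axis}, the line parallel to $e_{d-j+1}$ on which the last $j-1$ coordinates vanish. Far in the negative direction the axis is in the infinite cluster, and far in the positive direction it is isolated. Its last vertex in the infinite cluster therefore has the face $+e_{d-j+1}$, which we call \emph{forced at level $j$}.

Let $b_k(x)$ be the number of faces in the fiber of $x$ that are not forced at any level $j\le k$. Then
\begin{equation}\label{eq:b}
 b_k(x)=\sum_{y\in\{x\}\times\Z}b_{k-1}(y)-1 ,
\end{equation}
so $b_k(x)$ depends only on the fiber of $x$.

\begin{Lemma}\label{lem:plain}
We have $b_k(x)=0$ if and only if the fiber of $x$ is that of $\zeta^{k,g}$ for some $g$, called the \emph{label} of $x$. The label is determined by the edges towards any one neighbor of $x$. In particular, neighboring sites with $b_k=0$ have equal labels.
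\end{Lemma}
\begin{proof}
Only the ``only if'' part for $k\ge1$ needs an argument, and we use induction. By~\eqref{eq:b}, all sites in the column of $x$ except one, say $y$, have $b_{k-1}=0$. Their labels are constant below $y$ and constant above $y$, so they are dictated by the behavior at infinity. All faces in the fiber of $x$ are forced. In particular there is none in a negative direction. Hence the fiber of $y$ has the same non-isolated vertices as the one below it, and all edges between non-isolated vertices in the fiber of $x$ are open. There is also no face in the directions $\pm e_1,\dots,\pm e_{d-k}$. This describes $\zeta^{k,g}$, where $g$ is the last coordinate of $y$.
\end{proof}

A \emph{decoration of level $j$} is a finite connected subset of $\Z^{d-j}$. Consider $X=(\omega,\cA_0,\dots,\cA_{k-1})$, where $\cA_j$ is a finite set of decorations of level $j$. From now on, a fiber of level $j$ also records the decorations of lower levels that meet it. For a site $x$ of level $j\le k$, put
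\[
 s_j(x)=b_j(x)+\sum_{i<j}\sum_{A\in\cA_i}\#\{\text{sites of $A$ over }x\},\qquad D_j=\{x\in\Z^{d-j}:s_j(x)>0\},
\]
and $s_j(P)=\sum_{x\in P}s_j(x)$. Sites outside the \emph{defect set} $D_j$ are called \emph{plain}. By~\eqref{eq:b}, for finite $P\subset\Z^{d-k}$,
\begin{equation}\label{eq:column}
 |D_{k-1}\cap(P\times\Z)|\le s_{k-1}(P\times\Z)\le s_k(P)+|P| .
\end{equation}
We call $X$ a \emph{state of level $k$} if, for each $j<k$,
\begin{equation}\label{eq:state}
 \text{every $A\in\cA_j$ meets $D_j$, and $D_j$ has no finite $*$-component.}
\end{equation}
A fiber of level $j$ is \emph{standard} if it is an undecorated fiber of some $\zeta^{l,g}$ with $l\ge j$. Plain fibers are standard, and so are the sub-fibers of a standard fiber. By inspection, the column of a site with a standard fiber contains exactly one defect site, and the sites below and above it have two different labels.

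\begin{Lemma}\label{lem:connected}
Let $j<k$. Whether or not~\eqref{eq:state} holds, a $*$-component of $D_j$ that meets a standard column meets every column. In a state of level $k$, the set $D_j$ is $*$-connected.
\end{Lemma}
\begin{proof}
Let $S$ be such a component. By Lemmas~\ref{lem:top}(i) and~\ref{lem:plain}, the upper and lower parts of the standard column lie in different components of the complement of $S$. Since the last coordinate is bounded on $D_j$, it follows that $S$ separates all high sites from all low sites. So it meets every column. All but finitely many columns are standard. Hence every infinite component meets a standard column, and then all of them. There is thus only one infinite component.
\end{proof}

\subsection{Contours}
A \emph{contour of level $k$} of a state $X$ is a finite $*$-component $S$ of $D_k$, called its \emph{support}, together with the fibers over $\bar S$. Its size is $s_k(S)\ge|S|$. The contours of Theorem~\ref{thm:structure} are the translates of these objects, for all $k$.

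By Lemma~\ref{lem:top}(i), for each component $O$ of the complement of $S$, the label is constant on $\bar S\cap O$. (When $k=d-1$, this set is a single site.) Filling each $O$ with plain fibers of that label gives a state $X_\gamma$ whose only contour is $\gamma$.

Let $k\le d-2$. The finite components $O$ are the \emph{holes} of $\gamma$, and the label of the infinite one is its \emph{exterior label}. To \emph{erase} a contour that has no other contour in its holes is to fill its support and holes with plain fibers of the exterior label. Erasing all the contours of $X$, innermost first, gives a state that we denote by $X^\infty$.

These operations, and their inverses, preserve~\eqref{eq:state}. Indeed, by Lemma~\ref{lem:connected}, a finite component of $D_j$ avoids the plain fibers of level $k$. It would therefore lie over a single $*$-component $S$ of $D_k$ and be visible in the fibers over $\bar S$. The same is true of a decoration. So~\eqref{eq:state} is a condition on each component of $D_k$ separately.

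\begin{Lemma}\label{lem:count}
Either let $Y=\Z^{d-k}$, or let $Y=\bar D$ for a $*$-connected set $D$ and count only states with $D_k=D$. Let $P\subsetneq Y$ be finite. The number of states of level $k$ with prescribed standard fibers over $Y\setminus P$ and with $s_k(P)\le s$ is at most $C^{s+|P|}$.
\end{Lemma}
\begin{proof}
For $k=0$ it suffices to specify the edges incident to $P$, since the labels off $Y$ can then be read off. Let $k\ge1$.

We claim that $T=D_{k-1}\cap(Y\times\Z)$ is $*$-connected. The set $D_{k-1}$ is $*$-connected. An excursion of a $*$-path in it away from $Y\times\Z$ takes place over one component $O$ of the complement of $D$. Over $O$, the set $D_{k-1}$ has constant height, so the excursion can be rerouted over the connected set $\bar D\cap O$. This proves the claim.

Over $Y\setminus P$ the set $T$ is known and has one site per column. Over $P$ it has at most $s+|P|$ sites by~\eqref{eq:column}, and each $*$-component of this part touches one of at most $3^d|P|$ known sites. This leaves $C^{s+|P|}$ choices for $T$. The choice determines the labels off $Y$, and hence $D_{k-1}$ and all fibers off $P$.

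Now apply the induction hypothesis to $(\omega,\cA_0,\dots,\cA_{k-2})$, with $Y'=\bar D_{k-1}$ and $P'=Y'\cap(P\times\Z)$. Both $|P'|$ and $s_{k-1}(P')$ are at most $C(s+|P|)$. Finally, $\cA_{k-1}$ consists of connected sets of total size at most $s$, each of which meets $T$ over $P$. There are at most $C^{s+|P|}$ such families.
\end{proof}

Take $D=S$, and let $P$ be $\bar S$ minus one plain site, whose label we fix. We conclude that
\begin{equation}\label{eq:entropy}
 \text{up to translation, there are at most $C^s$ contours of size $s$.}
\end{equation}

\subsection{Weights}
Let $\lambda=vq^{-1/d}$, and let $N(\omega)$ be the number of nontrivial finite clusters. Sharing the factor $v$ of an open edge between its endpoints shows that the FK weight in $\Lambda$ is proportional to
\[
 q^{N(\omega)}\exp\Big(-\sum_{x\in\Lambda}J_0(x)\Big),\qquad J_0(x)=\frac{\log q}{2d}\,b_0(x)-\frac{\log\lambda}2\deg_\omega(x).
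\]
A nontrivial finite cluster meets at least $2d-1$ lattice lines and has at least two faces on each. None of its faces is forced. The factor $q$ that it earns is therefore outweighed by its faces, because
\begin{equation}\label{eq:gain}
 \frac1{2d}-\frac1{4d-2}\ge\frac1{6d}.
\end{equation}

Next, $N$ is additive: erasing a contour $\gamma$ lowers it by $N(X_\gamma)$. At a level $k\ge1$, this is because each nontrivial finite cluster lies over one component of $D_k$. At level $0$, the exterior part of $\bar S$ separates the support and holes from the rest of the lattice. It consists either of isolated vertices or of a connected set of vertices of full degree, and in both cases the claim follows.

We shall construct functions $J_k$ and $\psi_j$ by induction. For a box $Q\subset\Z^{d-k}$ and a state whose decorations lie over $Q$, set
\begin{equation}\label{eq:W}
 W_k^Q(X)=q^{N(\omega)}\exp\Big(-\sum_{x\in Q}J_k(x)\Big)\prod_{j<k}\prod_{A\in\cA_j}\psi_j^{Q\times\Z^{k-j}}(A,X).
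\end{equation}
The following properties will hold, where boxes may have infinite sides.
\begin{enumerate}
\item[(W1)] $J_k(x)$ depends only on the fiber of $x$. We have $|J_k(x)-\frac{\log q}{2d}b_k(x)|\le Cs_k(x)$, unless $k=0$ and $x$ is plain.
\item[(W2)] $0\le\psi_j^Q(A,X)\le\eps^{|A|}$, and this number depends only on $A$, on $\bar A\cap Q$ and on the fibers over $\bar A$.
\item[(W3)] $\psi_j$ and $J_{j+1}$ are invariant under translating all their arguments by $e_1,\dots,e_{d-j}$, and under the reflection $x_1\mapsto-x_1$.
\end{enumerate}
Let $\P_k$ be the law proportional to $W_k^{R_k}$ on the states of level $k$ whose fibers off $R_k$ are those of $\zeta$. Thus $\P_0=\phi^\zeta_{R'}$. For $k\ge1$, properties (W1), (W2) and inequality~\eqref{eq:gain} give
\begin{equation}\label{eq:Wbound}
 W_k^{R_k}(X)\le\eps^{s_k(R_k)},\qquad W_k^{R_k}(\zeta)\ge q^{-C|R_k|}.
\end{equation}
In particular, $\P_k$ is well defined by Lemma~\ref{lem:count}.

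For a contour supported in $Q$, let $\rho^Q(\gamma)=W_k^Q(X_\gamma)$ if $k\ge1$. As above, $\rho^Q(\gamma)\le\eps^{s(\gamma)}$. If $k=0$, let $\rho^Q(\gamma)$ be the ratio of the weights of $X_\gamma$ before and after $\gamma$ is erased. For $k\le d-2$ we then have
\[
 W_k^Q(X)=W_k^Q(X^\infty)\prod_\gamma\rho^Q(\gamma).
\]
For a hole $O$ of $\gamma$, let $Z_g(O)$ be the sum of $\prod\rho^Q$ over the ways of placing contours in $O$, not $*$-adjacent to the support of $\gamma$, on a background of label $g$. If $\gamma$ has exterior label $g$ and its holes have labels $g_O$, its \emph{activity} is
\[
 z^Q(\gamma)=\rho^Q(\gamma)\prod_O\frac{Z_{g_O}(O)}{Z_g(O)}.
\]
For $k\ge1$ the ratios equal $1$, by invariance under $e_{d-k+1}$. For $k=0$ we use the following result.

\begin{Theorem}[Pirogov--Sinai theory; see \cite{Za,BI,LMMRS}]\label{thm:PS}
If $q$ is large and $p=p_c$, then $|\log\lambda|\le1$, and every contour of level $0$ has activity at most $\eps^{s(\gamma)}$.
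\end{Theorem}

To match this with the literature, note that we have a translation-invariant contour model with two ground states, of energies $0$ and $-d\log\lambda$. For $|\log\lambda|\le1$ it satisfies the Peierls condition with a constant of order $\log q$, by~\eqref{eq:gain}. Also $|S|\le s(\gamma)\le2d|S|$. The general theory~\cite{Za,BI} gives a value of $\lambda$ in this range at which both ground states are stable, which is the stated bound. At that value the wired measure percolates and the free one does not, so it corresponds to $p_c$.

Thus $z^Q(\gamma)\le\eps^{s(\gamma)}$ at every level $k\le d-2$. It follows that
\begin{equation}\label{eq:levelpeierls}
 \P_k(\gamma_1,\dots,\gamma_r\text{ are contours of }X\mid X^\infty)\le\prod_i\eps^{s(\gamma_i)}.
\end{equation}
Indeed, choose a $\gamma_i$ that has none of the others in its holes, and sum over the contents of these holes. The result is $z^{R_k}(\gamma_i)$ times the weight of a set of states that have the same $X^\infty$ and contain the other $r-1$ contours. Now iterate.

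\subsection{Lowering the dimension}

\begin{Proposition}\label{prop:step}
Let $k\le d-2$, and suppose that $W_k$ has been defined. One can define $\psi_k$ and $J_{k+1}$ satisfying (W1)--(W3) so that the following holds. Let $X\sim\P_k$. Given $X$, include each decoration $A\subset R_k$ that meets $D_k(X^\infty)$ in $\cA_k$ independently, with odds $\psi_k^{R_k}(A,X^\infty)$. Then the law of $(X^\infty,\cA_k)$ is within total-variation distance $e^{-n}$ of $\P_{k+1}$.
\end{Proposition}
\begin{proof}
Write $Q=R_k$ and $D=D_k(X^\infty)$, and let $V_g$ be the set of plain sites of $X^\infty$ with label $g$. The states with a given $X^\infty$ have total weight $W_k^Q(X^\infty)Z$. By the usual resummation, $Z$ is the partition function of a gas of contours with activities $z^Q$. Their supports $S\subset Q$ are pairwise neither intersecting nor $*$-adjacent, and $\bar S\subset V_g$ if the exterior label is $g$. By~\eqref{eq:entropy} the cluster expansion~\cite{KP} converges. Grouping its terms according to the union $B$ of the sets $\bar S$ gives
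\[
 \log Z=\sum_g\sum_{B\subset V_g}\Phi_g^Q(B),\qquad|\Phi^Q_g(B)|\le\eps^{|B|}.
\]
Here $B$ is finite and connected. The number $\Phi_g^Q(B)$ depends on $Q$ only through $B\cap Q$, and it vanishes unless $B$ meets $Q$ and $B\subset\bar Q$.

Let $\Phi_g$ be the same function for $Q=\Z^{d-k}$, and let $j_g$ be the value of $J_k$ at a plain site of label $g$. The quantity
\[
 \Pi=\sum_{B\ni0}\frac{\Phi_g(B)}{|B|}-j_g
\]
does not depend on $g$. For $k\ge1$ this follows from symmetry. For $k=0$, both values equal the pressure, which is independent of the b.c. Since $j_0=0$, we have $|\Pi|\le1$.

Let $\delta=\sqrt\eps$, and let $\kappa:\Z^{d-k}\to Q$ be the nearest-point map. For a connected set $A\subset Q$, define
\[
 U(A)=\sum_{B:\,\kappa(B)=A}\Big[\sum_g\Phi_g^Q(B)1_{\{B\subset V_g\}}-\sum_g\Phi_g(B)\frac{|B\cap V_g\cap Q|}{|B|}+\delta^{|B|}|B\cap D\cap Q|\Big].
\]
With $a_k=\Pi+\sum_{B\ni0}\delta^{|B|}$, summing over $A$ yields
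\begin{equation}\label{eq:resum}
 \log Z-\sum_{x\in Q\setminus D}J_k(x)=\Pi|Q|-a_k|D\cap Q|+\sum_AU(A).
\end{equation}
Note that $U(A)$ depends only on $A$, on $\bar A\cap Q$ and on the fibers over $A\cup(\bar A\setminus Q)$.

Suppose that $A$ misses $D$, so that its label is constant. If $A$ has no neighbor outside $Q$, then only $B=A$ contributes and $U(A)=0$. Otherwise the label of $A$ is determined by the fiber of an outside neighbor, by Lemma~\ref{lem:plain}. In both cases $U(A)$ equals a number $U_0(A)$ that depends only on $A$, on $\bar A\cap Q$ and on the fibers over $\bar A\setminus Q$. If these fibers are incompatible with $A$ being plain, put $U_0(A)=0$. The sum $\sum_AU_0(A)$ does not depend on $X$. For $A$ meeting $D$, let
\[
 \psi_k^Q(A,X^\infty)=e^{U(A)-U_0(A)}-1 .
\]
This local formula makes sense for any box $Q$. Every $B$ that contributes to $U(A)$ meets $A$ and has at least $|A|$ sites. So the terms involving $\Phi$ add up to at most $(C\eps)^{|A|}$ in absolute value, in both $U(A)$ and $U_0(A)$. The terms involving $\delta$ add up to a number between $\delta^{|A|}$ and $(C\delta)^{|A|}$. This proves (W2) for large $q$.

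For a site $x$ of level $k+1$, let
\[
 J_{k+1}(x)=\sum_{y\in D_k\cap(\{x\}\times\Z)}\big(J_k(y)+a_k\big)-J^{\rm plain},
\]
where $J^{\rm plain}$ is the value of the sum when $x$ is plain. Then (W1) follows from~\eqref{eq:b} and~\eqref{eq:column}, and (W3) is inherited from the previous level.

Expand $\prod_A(1+\psi_k^Q(A,X^\infty))$ and use~\eqref{eq:resum}. We find that the law of $(X^\infty,\cA_k)$ is proportional to~\eqref{eq:W} at level $k+1$, except that $R_k$ takes the place of the cylinder $R_{k+1}\times\Z$, both as the domain and in the factors $\psi_j$. This weight also satisfies~\eqref{eq:Wbound}. It agrees with $W_{k+1}^{R_{k+1}}$ unless $D_k$, or a member of $\cA_k$, reaches the top or the bottom of $R_k$.

In that case $s_{k+1}(R_{k+1})\ge H_{d-k}/3$. Here we used~\eqref{eq:column}, the $*$-connectedness of $D_k$ together with the members of $\cA_k$, and the inequality $|R_{k+1}|\le Cn^{-2}H_{d-k}$. By Lemma~\ref{lem:count} and~\eqref{eq:Wbound}, this event has probability at most
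\[
 q^{C|R_{k+1}|}\sum_{s\ge H_{d-k}/3}C^{s+|R_{k+1}|}\eps^s\le\tfrac12e^{-n}
\]
under either law, and the proposition follows.
\end{proof}

At the last level the base is one-dimensional. The \emph{displacement} of a contour of level $d-1$ is its right label minus its left label. Since $D_{d-2}$ is $*$-connected, \eqref{eq:column} bounds its absolute value by $3s(\gamma)$. Consider the contours supported in $[-H_1,H_1]$, modulo translation by $e_2$. Let $\P^*$ be the gas of such contours, with activities $\rho^{R_{d-1}}$ and with disjoint, non-adjacent supports. Then $\P_{d-1}$ is $\P^*$ conditioned on the total displacement being zero.

\begin{Lemma}\label{lem:line}
$\P_{d-1}\le Cn^2\,\P^*$.
\end{Lemma}
\begin{proof}
Under $\P^*$, any given contours occur with probability at most $\prod_i\eps^{s(\gamma_i)}$. So the origin is uncovered with probability at least $1/2$. Given this event, the two halves are independent, and by (W3) they are mirror images in law. The displacement $\xi$ of the left half has $\mathbb E|\xi|\le H_1$. By the Markov and Cauchy--Schwarz inequalities, the two displacements cancel with probability
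\[
 \sum_m\P(\xi=m)^2\ge\frac1{4(4H_1+1)}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}
A \emph{core vertex} is one that has the face $+e_1$ or a face in a negative direction. Such faces are never forced. So core vertices lie over defect sites, and there are at most $s(\gamma)$ of them over the support $S$ of a contour $\gamma$. The \emph{body} of $\gamma$ is the set of vertices $x$ such that $x_1$ is the first coordinate of a site of $\bar S$, and $(x_2,\dots,x_d)$ is within $\ell^\infty$-distance $1$ of the corresponding coordinates of a core vertex over $S$. Property (B1) is immediate. Property (B2) follows from (B1) and~\eqref{eq:entropy}.

Sample $X_{d-1}\sim\P_{d-1}$. Given $X_{k+1}$, discard $\cA_k$, and sample $X_k$ from $\P_k$ conditioned on $X_k^\infty$ being the remaining state. If this is impossible, abort and put $\Gamma=\emptyset$. Otherwise, let $\Gamma$ consist of the contours of level $k$ of $X_k$, for all $k$. By Proposition~\ref{prop:step}, we can couple so that $X_0=\omega$ with probability at least $1-de^{-n}$. Inequality~\eqref{eq:peierls} follows from~\eqref{eq:levelpeierls} and Lemma~\ref{lem:line}. Let $\theta(a)$ be the label in $X_{d-1}$ of the largest plain site not exceeding $a$.

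\emph{Proof of (b).} Fix an interval of $t\ge L$ sites. For $t'>t$, there are at most $C^{t'}$ families of contours of level $d-1$, modulo $e_2$, that meet it and have total size $t'$. By Lemma~\ref{lem:line}, with probability $1-n^Ce^{-L}$ the contours meeting any such interval have total size at most $t$. The bound on displacements now gives (b). Likewise, by~\eqref{eq:peierls} and~\eqref{eq:entropy}, we may assume that all members of $\Gamma$ have size less than $L$.

\emph{Proof of (a) and (c).} We first observe that if $e$ is open and $e'=e\pm e_1$ is closed, then an endpoint of $e$ or $e'$ is a core vertex. If $e$ is parallel to $e_1$, take the common endpoint. Otherwise let $e=\{x,x+e_i\}$ and $y=x+e_i\pm e_1$. Either $y$ has the face $-e_i$, or $y$ is isolated and $x+e_i$ has the face $\pm e_1$.

Suppose that erasing a contour $\gamma$ changes an edge $e$. Translate $e$ along $e_1$ until the old and the new configurations first agree. The new configuration is constant along the way, so the old one changes at the last translation. This gives a core vertex, which must lie over the support of $\gamma$. Hence $e$ lies in the body of $\gamma$. Similarly, suppose that $X_{d-1}$ differs from $\zeta[\theta]$ on an edge. Translating this edge to the left shows that it lies in the body of a contour of level $d-1$. This proves the first half of (a).

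Let $K$ be a nontrivial finite cluster of $\omega$. By Lemma~\ref{lem:top}(ii), $\partial K$ lies in one $*$-component of $D_0$. If this is the infinite one, the edges at $\partial K$ are the same in $X_1$. The vertices of $\partial K$ are then in nontrivial finite clusters of $X_1$, so $\partial K$ lies over one $*$-component of $D_1$. Continuing in this way, we find a contour $\gamma\in\Gamma$ over whose support $\partial K$ lies.

On any line parallel to $e_1$ that meets $K$, the two extreme vertices of $K$ are core vertices in $\partial K$. Thus $K$ lies in the body of $\gamma$, which completes (a). Each edge from $K$ to the infinite component of its complement gives an unforced face of $\gamma$. So there are fewer than $L$ such edges, which proves (c).

For $\phi^\zero_{\Lambda^{(j)}}$ and $\phi^\one_{\Lambda^{(j)}}$ only level $0$ is needed. Since the complement of $\Lambda^{(j)}$ is connected, all holes lie in $\Lambda^{(j)}$, and~\eqref{eq:levelpeierls} holds with $X^\infty$ constant. The proof of (a) and (c) is unchanged. \qed

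\section{Proofs of Propositions~\ref{prop:junction} and~\ref{prop:transport}}\label{sec:proofs}

\subsection{Cross-sections of disagreement clusters}\label{sec:sparse}
Here too $C$ depends only on $d$. A connected union of bodies may well have more than $CL$ vertices. We show that it has at most $CL$ vertices in each slice, which is what keeps our bounds polynomial.

A \emph{chain} is a sequence of distinct contours in which consecutive bodies intersect. For $y\in R^+=\prod_i[-2H_i,2H_i]\cap\Z^d$ and an integer $t\ge1$, consider the strip
\[
 \Sigma(y,t)=\{x:\ |x_2-y_2|\le3^{d+3}t,\quad|x_i-y_i|\le1\text{ for }i\ge3\}.
\]
A \emph{$(y,t)$-bundle} is a set of contours of total size at most $t$ that can be split into a sequence of chains with the following property. The first body of each chain meets the slice of $y$, and its last body meets either $\Sigma(y,t)$ or a body of an earlier chain.

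\begin{Lemma}\label{lem:bundles}
There are at most $C^t$ $(y,t)$-bundles.
\end{Lemma}
\begin{proof}
Assign each chain to the line parallel to $e_1$ through a point where it is attached. If the chain has total size $t'$, then by (B1) this point is within distance $3t'$ of the slice of $y$. Given the line, specify this point, then the last contour, then a point shared with the previous body, and so on. By (B1) and (B2), there are at most $C^{t'}$ choices for the chain.

Now keep a queue of lines, initially those of $\Sigma(y,t)$. For each line in turn, list the chains assigned to it, and append to the queue the new lines that meet their bodies. Every chain is eventually listed, and at most $Ct$ lines are examined. This describes the bundle with at most $Ct$ bits.
\end{proof}

Call a family $\Gamma$ \emph{sparse} if, for all $t\ge L$ and $y\in R^+$, its intersection with any $(y,t)$-bundle has total size less than $t/2$. By~\eqref{eq:peierls} and Lemma~\ref{lem:bundles}, the family in Theorem~\ref{thm:structure} fails to be sparse with probability at most
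\[
 n^C\sum_{t\ge L}(2C)^t\eps^{t/2}\le n^Ce^{-L}.
\]
This is our last requirement on $q_0(d)$. Call $\omega$ \emph{regular} if (a)--(c) hold for some profile and some sparse family, and call $\zeta[\theta]$ (or $\zero$, or $\one$) its \emph{background}. Each measure in Theorem~\ref{thm:structure} gives the regular configurations probability at least $1-n^Ce^{-L}$. By (b), their profiles satisfy
\begin{equation}\label{eq:range}
 |\theta-u_2|\le7n^2 .
\end{equation}

If $\Gamma$ and $\Gamma'$ are both sparse, then
\begin{equation}\label{eq:union}
 \text{a subset of $\Gamma\cup\Gamma'$ of total size $t$ that is a $(y,t\vee L)$-bundle has $t<L$.}
\end{equation}
For a $(y,L)$-bundle, intersect the slice of $y$ with the union of $\Sigma(y,L)$ and the bodies of the bundle. Let $\cU$ be the family of all subsets of the sets so obtained. Its members have at most $CL$ vertices, and $|\cU|\le e^{CL}$.

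\begin{Lemma}\label{lem:thin}
Let $\Gamma,\Gamma'$ be sparse. Let $G$ be a connected set of edges in $R^+$, each of which lies in a body of $\Gamma\cup\Gamma'$. Then the first coordinates of the vertices of $G$ differ by at most $3L$, and its vertices in any slice form a member of $\cU$. In particular, $G$ has at most $CL^2$ vertices.
\end{Lemma}
\begin{proof}
Any two vertices $x,x'$ of $G$ are joined by a chain, which is a bundle for $y=(x_1,x_2',\dots,x_d')$. By~\eqref{eq:union} and (B1), $|x_1-x_1'|\le3L$.

Next let $y$ be a vertex of $G$. Go through the bodies that meet $G$ in the slice of $y$. For each one not yet listed, list a shortest chain from it to $y$ or to the bodies listed so far. The result is a bundle, and by~\eqref{eq:union} it is a $(y,L)$-bundle.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:junction}}\label{sec:swap}
We begin with a general remark. Take independent colored samples of $\phi^\zeta_\Lambda$ and $\phi^{\zeta'}_{\Lambda'}$, and let $V$ be a set of vertices. Consider the event that all components of bad edges that meet $V$ lie in $E_{\Lambda\cap\Lambda'}$. On this event, exchange the samples on these components. By \S\ref{sec:color}, this is a measure-preserving involution of the event, and it exchanges the restrictions to $E_V$. So the distance between the two marginals on $E_V$ is at most the probability of the complementary event.

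At a junction, \eqref{eq:range} shows that the backgrounds of two regular samples agree on $\Lambda_{2n}$. Indeed, in this box the non-isolated vertices of the background are those with $(x_d,\dots,x_3)\le(u_d,\dots,u_3)$ at the start of a run, and those with strict inequality at its end. By (a), every bad edge in $\Lambda_{2n}$ lies in a body. Since $CL^2<n$, Lemma~\ref{lem:thin} shows that no bad component meeting $\Lambda_n$ leaves $\Lambda_{2n}$. Apply the remark with $V=\Lambda_n$. \qed

\subsection{Proof of Proposition~\ref{prop:transport}}
Color a sample of $\mu$ and overwrite it, recoloring red any blue cluster that touches a newly opened edge. Let $\hat\nu$ be the resulting law. Among the edges incident to either domain, only a bounded number are treated differently by $\mu$ and $\pi$. So this map is boundedly many to one and changes $\hat w$ by a bounded factor, and the two partition functions have a bounded ratio. Hence $\hat\nu\le M\hat\pi$, and in particular $\nu\le M\pi$. We call an overwritten configuration regular if it comes from a regular one.

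We treat the case $\mu=\mu_u$ and $\pi=\mu_{u'}$, where $u_2'=u_2+\tau$ with $\tau=\pm1$. The other cases are simpler and are addressed at the end.

\medskip\noindent\emph{Step 1: locating the line.}
Let $\ell=3^{d+1}L$. For each $i$ with $|iL|\le H_1$, consider the row $\{(iL,a,u_3,\dots,u_d):a\in\Z\}$. Let $h_i(\omega)$ be the largest $a\in[-3n^3,3n^3]$ such that at least half of the $\ell$ edges of this row between $a-\ell$ and $a$ are open. If there is none, let $h_i(\omega)=0$. We call $h=(h_i)$ the \emph{reading} of $\omega$.

Let $\omega$ be regular. By~\eqref{eq:union}, the contours whose bodies meet a given segment of $\ell$ edges of the row have total size less than $L$. By (B1), fewer than $\ell/3$ edges of the segment then differ from the background. Therefore
\begin{equation}\label{eq:reading}
 \theta(iL)\le h_i(\omega)<\theta(iL)+\ell ,
\end{equation}
and translating $\omega$ by $\tau e_2$ adds $\tau$ to each $h_i$.

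Let $r$ be the law of $h$ under $\pi$, and let $r'$ be the law of $h+\tau$ under $\nu$. We claim that
\begin{equation}\label{eq:laws}
 \|r-r'\|\le n^Ce^{-L}.
\end{equation}
The translate of $\mu$ by $\tau e_2$ is the measure with b.c.\ $\zeta_{u'}$ on $R+\tau e_2$. Compare it with $\pi$ as in \S\ref{sec:swap}, taking $V=\{|x_2|\le4n^3\}$. For regular samples the backgrounds agree on $\{|x_2|>3n^3\}$. By Lemma~\ref{lem:thin}, no bad path leads from $V$ to $\{|x_2|\ge H_2-1\}$. This gives~\eqref{eq:laws}.

For a possible reading $a$, let $\cN(a)$ be the set of readings that can be obtained from it as follows. Choose at most four consecutive indices and change these entries arbitrarily. Add one constant from $\{-1,0,1\}$ to all entries on their left, and another to all entries on their right. This relation is symmetric, and $|\cN(a)|\le n^C$. Call $a$ \emph{exceptional} if $r(\cN(a))>e^Lr(a)$. Then
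\begin{equation}\label{eq:exceptional}
 \sum_{a\text{ exceptional}}r(a)\le e^{-L}\sum_ar(\cN(a))\le n^Ce^{-L}.
\end{equation}

Call a pair $(\hat\omega,\hat\omega')$ \emph{good} if both configurations are regular and $h(\omega)+\tau=h(\omega')=a$ for a non-exceptional $a$. Give it the mass
\begin{equation}\label{eq:mass}
 m(\hat\omega,\hat\omega')=\frac{\hat\nu(\hat\omega)\,\hat\pi(\hat\omega')}{r(a)\vee r'(a)}\le\frac{M\,\hat\pi(\hat\omega)\,\hat\pi(\hat\omega')}{r(a)} .
\end{equation}
The marginals of $m$ are at most $\hat\nu$ and $\hat\pi$. By~\eqref{eq:laws} and~\eqref{eq:exceptional}, its total mass is at least $1-n^Ce^{-L}$.

\medskip\noindent\emph{Step 2: the paths.}
Fix a good pair, with profiles $\theta,\theta'$ and families $\Gamma,\Gamma'$, and consider its bad edges in $E_\Lambda$. By~\eqref{eq:reading} and (b), $|\theta-\theta'|\le\ell+12L+1$. So by (a), each bad edge lies in a body of $\Gamma\cup\Gamma'$ or in the ribbon
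\[
 \cS=\{x:\ |x_2-\theta(x_1)|\le3^{d+2}L,\quad|x_i-u_i|\le1\text{ for }i\ge3\}.
\]
Lemma~\ref{lem:thin} applies to every bad component that avoids $\cS$.

We claim that the bad components meeting $\cS$, taken together, also meet each slice $\{x_1=j\}$ in a member of $\cU$. Each of their vertices in this slice lies in $\cS$, or in a body that is joined to $\cS$ by a chain. List such chains as in Lemma~\ref{lem:thin}, and let $t$ be their total size. They lie in $\{|x_1-j|\le3t\}$. By (b), this part of $\cS$ is contained in $\Sigma(y,t\vee L)$ for $y=(j,\theta(j),u_3,\dots,u_d)$. Now~\eqref{eq:union} gives $t<L$, and the claim follows.

Call a bad component \emph{short} if the first coordinates of its vertices differ by at most $3L$, and \emph{long} otherwise. All long components meet $\cS$. We order the bad edges in rounds indexed by increasing $j$. In round $j$ we first list the short components whose smallest first coordinate is $j$, one component after another, each from left to right. We then list the edges of long components whose smaller first coordinate is $j$. Ties are broken by a fixed rule, so the order depends only on the set of bad edges.

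Let $(\hat\eta_t,\hat\eta_t')$ be obtained from $(\hat\omega,\hat\omega')$ by exchanging the first $t$ bad edges. Forgetting colors, $(\eta_t)$ is a path from $\omega$ to $\omega'$ that changes at most one edge at a time. It has three properties.
\begin{enumerate}[(i)]
\item The triple $(\hat\eta_t,\hat\eta_t',t)$ determines $(\hat\omega,\hat\omega')$, since it determines the bad edges and their order.
\item Let $U_t$ be the set of vertices that meet both an exchanged and an unexchanged bad edge. It lies in two slices of the long components and two slices of one short component. So it is a union of four members of $\cU$.
\item During round $j$, all bad edges in the slices $x_1<j$ have been exchanged, and none in the slices $x_1>j+3L$. So $h(\eta_t)$ and $h(\eta_t')$ both belong to $\cN(a)$.
\end{enumerate}

\medskip\noindent\emph{Step 3: the congestion.}
Extend $\hat w$ to colorings with conflicts by the same formula. The edges at a vertex outside $U_t$ are transferred together or not at all, and so is any blue component that avoids $U_t$. Hence all conflicts of $\hat\eta_t$ and $\hat\eta_t'$ lie in $U_t$, and
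\[
 \hat w(\hat\omega)\,\hat w(\hat\omega')\le e^{CL}\,\hat w(\hat\eta_t)\,\hat w(\hat\eta_t').
\]
For any $\eta$ and any set $U$, the colorings of $\eta$ whose conflicts lie in $U$ have total weight at most $C^{|U|}w(\eta)$. Indeed, closing the edges of $E_\Lambda$ at $U$ removes the conflicts, is at most $C^{|U|}$ to one, and changes $\hat w$ and $w$ by factors of at most $C^{|U|}$. Sum over the $e^{CL}$ possible sets $U_t$ and use (i). For all $t,\eta,\eta'$ we obtain
\[
 \sum_{\text{good pairs}:\ \eta_t=\eta,\ \eta'_t=\eta'}\hat\pi(\hat\omega)\,\hat\pi(\hat\omega')\le e^{CL}\pi(\eta)\,\pi(\eta').
\]
Now sum over $\eta'$, using (iii) and~\eqref{eq:mass}:
\[
 m(\eta_t=\eta)\le e^{CL}\pi(\eta)\sum_{\substack{a\in\cN(h(\eta))\\ a\text{ not exceptional}}}\frac{r(\cN(a))}{r(a)}\le e^{C'L}\pi(\eta).
\]
Here and below, powers of $n$ are absorbed using $L\ge\log n$.

Write $\eta^e$ for $\eta$ with the edge $e$ flipped. The paths have length at most $|E_\Lambda|$, so telescoping along them gives
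\[
 |\nu(f)-\pi(f)|\le e^{CL}\sum_\eta\pi(\eta)\sum_{e\in E_\Lambda}|f(\eta^e)-f(\eta)|+n^Ce^{-L}\|f\|_\infty .
\]
The flip rates are bounded below, so by Cauchy--Schwarz the first term is at most $e^{CL}\sqrt{\cE(f,f)}$. This is the required bound.

Finally, suppose that $\mu$ and $\pi$ are both free or both wired. The two backgrounds then coincide, and Lemma~\ref{lem:thin} applies to every bad component. Steps 2 and 3 go through with no readings and no ribbon, taking $m=\hat\nu\otimes\hat\pi$ on the regular pairs. \qed

\section{Proof of Theorem~\ref{thm:Potts}}

We construct a chain on the Edwards--Sokal space of $\Lambda_n$ that recolors only small clusters. We bound its mixing time with the process $Y$ of \S\ref{sec:pf1}, and then compare it with the Glauber dynamics.

Keep $Y$ and $t_*$ as they were for the free b.c., and continue $Y$ after time $t_*$ as the stationary dynamics for $\phi^\zero_{\Lambda_n}$. Let $L'$ be a multiple of $\log n$, to be chosen below, and let ``small'' mean $L'$-small. The auxiliary chain makes the following heat-bath moves, each at rate one.
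\begin{itemize}
\item At a vertex: if its cluster is small, give the cluster a uniform color.
\item At an edge $e=xy$: let $K_x,K_y$ be the clusters of $x,y$ when $e$ is closed. Resample $\omega(e)$ jointly with the colors of those of $K_x,K_y$ that are small.
\end{itemize}
This chain is reversible for the Edwards--Sokal measure. The edge $e$ becomes open with probability $p$ if $K_x=K_y$. It does so with probability $v/(v+q)$ if $K_x\ne K_y$ and one of them is small, and with probability at most $p$ otherwise. In the first two cases this is the rule of the FK dynamics. We drive the edge moves by the grand coupling.

Consider the event that, at some ring before time $2t_*+n$ of an edge $e$ that is being updated in $Y$, the configuration $Y$ with $e$ closed has a finite cluster that is not small. At any time, the law of $Y$ is at most $M$ times the current measure of the schedule, and closing $e$ costs another constant factor. So by Theorem~\ref{thm:structure}(c), this event has probability at most $t_*n^Ce^{-L'}$. We choose $L'$ so that this is $o(1)$. Assume that the event does not occur and that the scheme does not fail.

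Then the edge configuration of the auxiliary chain stays below $Y$, whatever the initial state. Only the third case above needs checking. In that case the clusters of $x$ and $y$ in $Y$, with $e$ closed, are not small. They are therefore infinite and hence equal, so $Y$ opens $e$ with probability $p$.

After time $t_*$ there is no infinite cluster in $Y$. So all clusters of the auxiliary chain are small, apart from an event of probability $o(1)$, and its edges follow the FK dynamics exactly. By~\eqref{eq:coalesce}, with probability $1-o(1)$ two copies started from arbitrary states have the same edges from time $2t_*$ on. From then on we use the same new colors in both copies. The spins agree once every vertex has been updated, which happens within a further time $n$ with probability $1-o(1)$. Thus the auxiliary chain has polynomial mixing time. Consequently, every function $f$ of the spins satisfies
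\[
 \operatorname{Var}(f)\le n^C\,\cE_{\rm aux}(f,f).
\]

A move of the auxiliary chain changes spins only inside a set $G=(F\cup F')\cap\Lambda_n$, where $F,F'$ are as in the definition of a small set. By Lemma~\ref{lem:top}(ii), there are at most $e^{CL'}$ such sets $G$. Let $f_G$ be the conditional expectation of $f$ given the spins outside $G$. If $\sigma$ and $\sigma'$ agree outside $G$, then
\[
 (f(\sigma)-f(\sigma'))^2\le2(f-f_G)^2(\sigma)+2(f-f_G)^2(\sigma').
\]
In equilibrium, the spins have the Potts law both before and after a move. Hence
\[
 \cE_{\rm aux}(f,f)\le n^C\sum_G\mathbb E(f-f_G)^2 .
\]

Each slice contains at most $2L'$ vertices of $G$, because every line parallel to $e_1$ that meets $F$ contains a boundary edge of $F$. Ordering $G$ slice by slice shows that its cut-width is at most $CL'$. By the standard canonical path bound (see e.g.~\cite{BKMP}), the Glauber dynamics in $G$ then has inverse gap at most $|G|e^{CL'}$ under any b.c. So $\mathbb E(f-f_G)^2$ is at most $n^C$ times the Dirichlet form of the Glauber dynamics on $\Lambda_n$. Altogether, this dynamics has polynomial inverse gap, and hence polynomial mixing time. \qed

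\end{document}
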